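# The complexity of multistage stochastic programming: nested sampling is optimal, and linear problems are PSPACE-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two-stage stochastic programs can be solved to moderate accuracy by sampling. Multistage programs have long been believed to be intractable at that accuracy, and we prove it. For fixed $T$, the dimension-free minimax sample complexity of $T$-stage convex stochastic programming is $\Theta(\varepsilon^{-2(T-1)})$, over all algorithms with a conditional sampling oracle. In dimension $n$, with arbitrary norms, it is $\tilde\Theta(n^{T-1}\varepsilon^{-2})$. When $T$ is part of the input, approximating a multistage stochastic linear program within $1/4$ is PSPACE-hard. This holds with fixed complete recourse, coefficients in $\{0,\pm1\}$, and one independent fair coin per stage on the right-hand side. It extends to robust and distributionally robust models.

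## 1. Introduction

Bertsimas, Shtern and Sturt [1] sought a data-driven method for stochastic linear optimization that is both scalable and asymptotically optimal. They found one for two stages, and asked whether near-optimal approximations exist for other robust formulations. Their companion paper [2] treats many stages, but gives no tightness guarantee for its tractable approximations. A technical question left in [1] has since been settled by Dai and Ho [3]. We address the question behind both papers: can any method remain scalable and near-optimal as stages are added?

### 1.1 Previous results

**Sample complexity.** Shapiro and Nemirovski [4] and Shapiro [5] showed that nested sample average approximation (SAA) succeeds with $\tilde O((n/\varepsilon^2)^{T-1})$ scenarios. From this, [4] argued that multistage problems are generically intractable even at moderate accuracy. Lan and Zhou [6] obtain the same exponent of $\varepsilon$ by stochastic approximation.

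This growth is often quoted as necessary. To my knowledge, the existing exponential lower bounds concern particular methods, namely SAA [7] and dual dynamic programming [8]. Lower bounds for general Markov decision processes [9] rely on actions steering the random process, which cannot happen here.

Recent work suggests that the barrier might be avoidable. For a fixed error *per stage*, the algorithms of [10, 11] avoid exponential dependence on $T$. Şen, Hu and Kuhn [12] obtain $\tilde O(\varepsilon^{-2})$ for nested expectations. They propose the goal of multistage methods with complexity $\varepsilon^{-p}$, where $p$ is independent of $T$.

**Computational complexity.** Two-stage problems with fixed recourse are #P-hard at exponentially fine accuracy [13, 14]; see also [15]. Dyer and Stougie [13] proved PSPACE-hardness for a non-standard multistage model in which probabilities depend on decisions, leaving the standard model open. Other PSPACE-hardness results [16, 17] use discrete decisions.

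### 1.2 Model

Let $T\ge2$, let $\xi_2,\dots,\xi_T$ be a finitely supported random process, and write $\xi_{[t]}=(\xi_2,\dots,\xi_t)$. Consider

$$v^*=\min\ \mathbb E\Big[f_1(x_1)+\sum_{t=2}^T f_t(x_{t-1},x_t,\xi_t)\Big],\qquad x_t=x_t(\xi_{[t]})\in X_t. \tag{1}$$

Each $X_t$ is a nonempty compact convex set of diameter at most $D$ in a finite-dimensional normed space. Each $f_t$ is jointly convex in the decisions, is $L$-Lipschitz in each decision, and takes values in $[0,LD]$. The dynamic programming equations are $W_T=0$ and

$$Q_t(x,\xi_{[t]})=\min_{y\in X_t}\{f_t(x,y,\xi_t)+W_t(y,\xi_{[t]})\},\qquad W_{t-1}(x,\xi_{[t-1]})=\mathbb E[Q_t(x,\xi_{[t]})\mid\xi_{[t-1]}].$$

Put $V=f_1+W_1$, so that $v^*=\min V$.

An algorithm knows all $X_t$ and $f_t$, and may be randomized, adaptive and computationally unbounded. In one *call*, it submits any history $\xi_{[t-1]}$ of positive probability and receives a fresh conditional sample of $\xi_t$. There are two tasks, each to be solved with probability at least $2/3$:

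- **Decision:** output $x_1\in X_1$ with $V(x_1)\le v^*+\varepsilon$.
- **Value:** output $\hat v$ with $|\hat v-v^*|\le\varepsilon$.

The *sample complexity* is the least number of calls that suffices for all instances. By scaling, it depends on $L,D,\varepsilon$ only through $\kappa=LD/\varepsilon$.

### 1.3 New results

**Theorem 1.** *For Euclidean norms and unrestricted dimension, and all $T\ge2$ and $\kappa\ge30\sqrt T$, the sample complexity $N$ of either task satisfies*

$$\Big(\frac{\kappa}{30\sqrt T}\Big)^{2(T-1)}\le N\le 2\,(6T\kappa)^{2(T-1)}.$$

The contribution is the lower bound. The exponent in the upper bound is known, and we give a short proof for our exact class. The obstruction is already present in small linear programs.

**Corollary 2.** *Consider instances that are stochastic linear programs with fixed, relatively complete recourse and randomness only on the right-hand side. The following hold for either task.*

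*(a) For every $T$, instances of size $\mathrm{poly}(T)$ with $\kappa=O(\sqrt T)$ require $2^{T-1}$ calls.*

*(b) For fixed $T$ and $\alpha>0$, there are arbitrarily large $\kappa$ for which instances with $O(\kappa^2)$ variables and constraints require $\kappa^{2(T-1)-\alpha}$ calls.*

Thus no bound of the form $F(T)\,(\text{size}/\varepsilon)^p$ is possible with $p$ independent of $T$. In bounded dimension the goal of [12] can be reached, and we determine its price.

**Theorem 3.** *There are absolute constants $\gamma_1,\gamma_2,n_0>0$ with the following property. For arbitrary norms and dimension at most $n$, where $n\ge n_0$ and $\kappa\ge10^T$, the sample complexity of the decision task satisfies*

$$(\gamma_1n)^{T-1}\kappa^2\le N\le(\gamma_2\,n\log^3\kappa)^{T-1}\kappa^2.$$

Finally, suppose that the distribution is known and stagewise independent. Let $\xi_2,\dots,\xi_T$ be independent fair coins in $\{0,1\}$, and consider

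$$v^*=\min\ \mathbb E\sum_{t=1}^T\|A_tx_{t-1}+B_tx_t-b_t-h_t\xi_t\|_1,\qquad x_t=x_t(\xi_{[t]})\in[0,1]^{n_t}. \tag{2}$$

The terms $A_1x_0$ and $h_1\xi_1$ are absent. All data are listed explicitly and have entries in $\{0,\pm1\}$. Splitting each residual into its positive and negative parts makes (2) a linear program with fixed complete recourse. Its Lipschitz constants and diameters are polynomially bounded.

**Theorem 4.** *For problem (2):*

*(a) It is PSPACE-hard to distinguish $v^*=0$ from $v^*\ge3/4$.*

*(b) It is PSPACE-hard to find a $1/4$-optimal first-stage decision, even when $n_1=1$.*

*(c) Both tasks can be solved to accuracy $2^{-p}$ in space polynomial in $p$ and the input size.*

Section 5.3 gives the consequences for robust optimization, decision rules and data-driven methods.

**Ideas used.** We let a policy act as the prover in an interactive proof, with the noise as the verifier's coins. A fractional decision is then a randomized strategy, so convexity gives the prover no advantage. The ingredients are secret sharing with codes [18, 19], the proof of IP = PSPACE [20–22], and the flow formulation of Markov decision processes [23]. Low-degree encodings give query lower bounds in [24], and codes give single-stage SAA lower bounds in [25].

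## 2. Hiding the optimal decision in a scenario tree

Let $\mathbb F$ be a finite field. Let $\mathcal C$ be a linear space of words $c=(c_0,c_1,\dots,c_m)\in\mathbb F^{m+1}$, containing a word with $c_0\ne0$. We use two parameters of this code.

- It has *threshold* $k$ if, for uniform $c\in\mathcal C$, every set of fewer than $k$ of the coordinates $c_1,\dots,c_m$ is jointly independent of $c_0$.
- Its *distance* $\rho$ is the minimum fraction of nonzero entries among $c_1,\dots,c_m$, over words with $c_0\ne0$. We assume $\rho>0$.

Label the complete $m$-ary tree of height $h$ with elements $\ell(w)\in\mathbb F$. The labelling is *consistent* if $(\ell(w),\ell(w1),\dots,\ell(wm))\in\mathcal C$ at every internal node $w$. A *random labelling with root $s$* is generated downward from the root label $s$. At each internal node $w$, we draw a uniform word with $c_0=\ell(w)$ and give child $wi$ the label $c_i$.

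**Lemma 5.** *For any set $S$ of fewer than $k^h$ leaves, the law of $\ell|_S$ does not depend on $s$.*

*Proof.* For $h=0$, the set $S$ is empty. For $h\ge1$, call a child of the root heavy if its subtree contains at least $k^{h-1}$ elements of $S$. Fewer than $k$ children are heavy, so the joint law of their labels does not depend on $s$. Given the children's labels, the subtrees are independent. By induction, the labels on $S$ in any other subtree have a law that does not depend on that subtree's root label. ∎

**The program.** Encode a word $c$ as the array $\chi(c)[i,a]=\mathbf 1\{c_i=a\}$, for $0\le i\le m$ and $a\in\mathbb F$. Let

$$X_1=\dots=X_{T-1}=X:=\operatorname{conv}\{\chi(c):c\in\mathcal C\},$$

and let $X_T$ be a single point. Each row $x[i,\cdot]$ of a point of $X$ is a probability vector.

A consistent labelling of the tree of height $T-1$ defines the noise. Draw $i_2,\dots,i_T$ independently and uniformly from $\{1,\dots,m\}$. Set $\xi_t=i_t$ for $t<T$, and $\xi_T=(i_T,\ell(i_2\cdots i_T))$. The costs are

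$$f_t(x,y,i)=\|x[i,\cdot]-y[0,\cdot]\|_\infty\quad(1<t<T),\qquad f_T(x,y,(i,a))=1-x[i,a].$$

They are convex, take values in $[0,1]$, and are $1$-Lipschitz in each decision for both $\ell_\infty$ and $\ell_2$. Only the law of $\xi_T$ depends on the labelling.

**Lemma 6.** *Let $2\le t\le T$ and $w=i_2\cdots i_t$. If $x[i_t,\cdot]$ is a probability vector, then*

$$Q_t(x,w)\ge\rho^{T-t}\big(1-x[i_t,\ell(w)]\big). \tag{3}$$

*Equality holds if $x[i_t,\ell(w)]=1$, and always holds if $\mathbb F=\mathbb F_2$. If $c$ is the word at the root, then $W_1(y)\ge\rho^{T-1}(1-y[0,c_0])$ on $X$, and $W_1(\chi(c))=0$.*

*Proof.* For all $c\in\mathcal C$ and $y\in X$,

$$\frac1m\sum_{i=1}^m\big(1-y[i,c_i]\big)\ge\rho\,\big(1-y[0,c_0]\big). \tag{4}$$

Both sides are affine in $y$, so it suffices to check $y=\chi(c')$. If $c'_0=c_0$, the right side is zero. Otherwise, apply the definition of $\rho$ to $c-c'$.

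Now use backward induction. At $t=T$, (3) is an equality by definition. Let $t<T$, and let $c$ be the word at $w$. The induction hypothesis and (4) give

$$W_t(y,w)\ge\rho^{T-t}(1-y[0,c_0]),\qquad W_t(\chi(c),w)=0.$$

For $t=1$ this is the last assertion. For $t\ge2$, add the inequality $f_t(x,y,i_t)\ge\rho^{T-t}(y[0,c_0]-x[i_t,c_0])$ to obtain (3).

If $x[i_t,c_0]=1$, then $y=\chi(c)$ attains equality. Over $\mathbb F_2$, let $c^*$ attain the distance, put $\alpha=1-x[i_t,c_0]$, and take $y=(1-\alpha)\chi(c)+\alpha\chi(c+c^*)$. Then $f_t=0$, and equality at stage $t+1$ gives $W_t(y,w)=\rho^{T-t}\alpha$. ∎

**Proposition 7.** *In the Euclidean norm, if $\kappa\ge5\sqrt{2(m+1)}\,\rho^{-(T-1)}$, then both tasks require at least $k^{T-1}$ calls.*

*Proof.* Put $g=\rho^{T-1}$ and $f_1(x)=\frac g2x[0,1]$. We may take $L=1$ and $D=\sqrt{2(m+1)}$, so $\varepsilon\le g/5$. Let the root label be $s\in\{0,1\}$. Lemma 6 gives two cases.

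- If $s=0$, then $v^*=0$ and $V(x)\ge\frac{3g}2x[0,1]$. An $\varepsilon$-optimal $x$ has $x[0,1]\le2/15$.
- If $s=1$, then $V(x)\ge g-\frac g2x[0,1]$ and $v^*=g/2$. An $\varepsilon$-optimal $x$ has $x[0,1]\ge3/5$.

So a correct answer to either task determines $s$.

Run an algorithm that makes fewer than $k^{T-1}$ calls on a random labelling with root $s$. Fix its random bits and the uniform indices drawn by the oracle. Each call reveals at most one leaf label. A given transcript therefore occurs exactly when $\ell$ takes prescribed values on a prescribed set of fewer than $k^{T-1}$ leaves. By Lemma 5, its probability does not depend on $s$.

The output thus has the same law for $s=0$ and $s=1$. On some labelling, the algorithm succeeds with probability at most $1/2$. ∎

## 3. Proofs of Theorem 1 and Corollary 2

### 3.1 Lower bound

Choose a prime $q$ with $m<q\le2m$, and let $1\le k\le m$. The Reed–Solomon code consists of the words $(p(0),\dots,p(m))$, where $p$ is a polynomial over $\mathbb F_q$ of degree less than $k$. By interpolation, any $k$ coordinates of a uniform word are independent, so the code has threshold $k$. Counting roots gives $\rho\ge1-(k-1)/m$.

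Take $m+1=\lfloor(\kappa/20)^2\rfloor\ge4$ and $k=\lfloor m/T\rfloor+1$. Then $\rho^{T-1}\ge(1-1/T)^{T-1}\ge1/e$. Since $5\sqrt2\,e<20$, Proposition 7 applies. Finally,

$$k\ge\frac{m+1}T\ge\frac{\kappa^2}{800\,T}\ge\Big(\frac\kappa{30\sqrt T}\Big)^2.\qquad∎$$

### 3.2 Upper bound

We use the regret bound for online gradient descent [26]. Let $\phi_1,\dots,\phi_\nu$ be convex $G$-Lipschitz functions on a compact convex set of Euclidean diameter at most $D$. The method produces points $y_j$, each depending only on $\phi_1,\dots,\phi_{j-1}$, with

$$\frac1\nu\sum_j\phi_j(y_j)\le\min_y\frac1\nu\sum_j\phi_j(y)+\frac{GD}{\sqrt\nu}.$$

Grow a scenario tree with $\nu=\lceil36(T-1)^2\kappa^2\rceil$ conditionally independent children per node. This takes at most $2\nu^{T-1}\le2(6T\kappa)^{2(T-1)}$ calls. Let $\hat Q_t$ be the cost-to-go functions of the sampled tree. They are convex and $L$-Lipschitz. Interpret $Q_1$ as $v^*$, and $\hat Q_1$ as the SAA value $\hat v$.

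Put $\delta=2LD/\sqrt\nu$. We claim that, for every fixed history and every fixed $x$,

$$Q_t(x)-(T-t)\delta\le\mathbb E\hat Q_t(x)\le Q_t(x). \tag{5}$$

This is trivial for $t=T$. For $t<T$, set

$$F(y)=f_t(x,y,\xi_t)+W_t(y),\qquad\phi_j(y)=f_t(x,y,\xi_t)+\hat Q_{t+1}(y,\text{child }j).$$

The $\phi_j$ are independent, convex and $2L$-Lipschitz. By induction, $F-(T-t-1)\delta\le\mathbb E\phi_j\le F$ pointwise. Since $\hat Q_t(x)=\min_y\frac1\nu\sum_j\phi_j(y)$, the upper inequality in (5) follows. Since $y_j$ is independent of $\phi_j$, the regret bound gives

$$Q_t(x)=\min F\le\frac1\nu\sum_j\mathbb EF(y_j)\le\mathbb E\hat Q_t(x)+(T-t)\delta. \tag{6}$$

This proves (5).

At the root, $(T-1)\delta\le\varepsilon/3$. By (5), (6) and convexity, the average $\bar y$ of the root iterates satisfies $\mathbb EV(\bar y)-v^*\le\varepsilon/3$. By Markov's inequality, it solves the decision task.

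Resampling one subtree of the root changes $\hat v$ by at most $(T-1)LD/\nu$. The Efron–Stein inequality gives $\operatorname{Var}\hat v\le\varepsilon^2/72$. The bias is at most $\varepsilon/3$, so $\hat v$ solves the value task by Chebyshev's inequality. ∎

### 3.3 Proof of Corollary 2

For $1<t<T$, the cost $f_t(x,y,i)$ is the least $z\ge0$ such that

$$z\ge\pm(x[j,a]-y[0,a])-\mathbf 1\{j\ne i\}\quad\text{for all }j,a.$$

Likewise, $f_T(x,y,(i,a))$ is the least $z\ge0$ with $z\ge1-x[j,a']-\mathbf 1\{(j,a')\ne(i,a)\}$ for all $j,a'$. Randomness enters only through the indicators on the right-hand side. It remains to describe $X$ compactly, using auxiliary variables local to each stage.

(a) Use the Reed–Solomon code with $m=T$ and $k=2$. Then $\rho^{T-1}\ge1/e$, and $X$ has at most $4T^2$ vertices. Apply Proposition 7.

(b) Let $\mathcal C$ be the Reed–Solomon code with $m=2k$, so $\rho\ge1/2$. Let $\mathcal C^{(h)}$ consist of the vectors (root label, leaf labels) of consistent labellings of height $h$. This is a linear code. It has threshold $k^h$ by Lemma 5. Its distance is at least $2^{-h}$, because at least half the children of a nonzero node are nonzero.

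To describe its polytope, assign a probability distribution on $\mathcal C$ to each internal node. Whenever $wi$ is internal, require the marginal of $c_i$ at $w$ to equal the marginal of $c_0$ at $wi$. Sampling downward turns any solution into a distribution on consistent labellings with these marginals. Hence the root and leaf marginals range exactly over the polytope of $\mathcal C^{(h)}$. For fixed $k$, this description has size $O((2k)^h)$.

Proposition 7 applies with $\kappa=10(2k)^{h/2}2^{h(T-1)}$ and gives the lower bound $k^{h(T-1)}$. The program has size $O(\kappa^2)$. As $h\to\infty$,

$$\frac{\log k^{h(T-1)}}{\log\kappa}\to\frac{(T-1)\log k}{\frac12\log(2k)+(T-1)\log2}.$$

This limit exceeds $2(T-1)-\alpha$ when $k$ is large. ∎

**Remark.** Suppose we ask for error $\eta$ per stage, meaning $\varepsilon=\eta TLD$. Taking $T=\lfloor(60\eta)^{-2/3}\rfloor$ in Theorem 1 gives the lower bound $\exp(\Omega(\eta^{-2/3}))$. For our class, a guarantee polynomial in $T$, in the style of [10, 11], must therefore be exponential in a power of $1/\eta$.

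## 4. Proof of Theorem 3

Throughout this section, $L=D=1$ and $\varepsilon=1/\kappa$.

### 4.1 Lower bound

**A binary code.** Put $m=\lfloor n/2\rfloor-1$ and $r=\lfloor m/2\rfloor$. Fix a nonzero $g_0\in\mathbb F_2^r$, draw $g_1,\dots,g_m\in\mathbb F_2^r$ independently and uniformly, and let

$$\mathcal C=\{(\langle g_i,u\rangle)_{i=0}^m:u\in\mathbb F_2^r\}.$$

At most $2^{0.47m}$ subsets of $\{1,\dots,m\}$ have size at most $m/10$. So the probability that some $u\ne0$ gives at most $m/10$ nonzero entries among $c_1,\dots,c_m$ is at most $2^{r-0.53m}$. The probability that $g_0$ is a sum of at most $m/10$ of the other $g_i$ is at most $2^{0.47m-r}$. Both bounds tend to zero. Thus, for $n\ge n_0$, there is a binary code with distance $\rho\ge1/10$ and threshold $k\ge m/10$.

**The instance.** Use the $\ell_\infty$ norm and modify the root of the program in Section 2. Let $f_1=0$, and let $X_1$ consist of all arrays with $m$ rows that are probability vectors on $\mathbb F_2$. Give the root $mJ$ equally likely children $(i,j)$, where $i\le m$ and $j\le J$. At child $(i,j)$, the stage-two cost uses row $i$ of $x_1$.

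Put $\theta=20\cdot10^{T-2}\varepsilon\le1/5$. Draw $\sigma\in\{\pm1\}^m$ uniformly, and then draw independent bits $b_{ij}\sim\mathrm{Bernoulli}(\frac12+\theta\sigma_i)$. The tree of height $T-2$ rooted at $(i,j)$ receives an independent random labelling with root $b_{ij}$. With $\beta_i=\frac1J\sum_jb_{ij}$, the equality case of Lemma 6 gives

$$V(x)=\frac{\rho^{T-2}}m\sum_{i=1}^m\Big(\beta_i(1-x[i,1])+(1-\beta_i)\,x[i,1]\Big).$$

Choose $J$ so large that, with probability at least $0.99$, we have $\sigma_i(2\beta_i-1)\ge\theta$ for all $i$. Given an output $x$, guess $\sigma_i=1$ if $x[i,1]>1/2$, and $\sigma_i=-1$ otherwise. Let $\mathrm{err}$ be the fraction of wrong guesses. On the event just described,

$$V(x)-v^*\ge\rho^{T-2}\theta\,\mathrm{err}/2\ge10\,\varepsilon\,\mathrm{err}.$$

An algorithm that solves the decision task therefore has

$$\mathbb E\,\mathrm{err}\le0.1+\tfrac13+0.01<0.45. \tag{7}$$

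**Reduction to coin tossing.** Suppose the algorithm makes at most $N$ calls. We simulate it using only tosses of $m$ coins with biases $\frac12+\theta\sigma_i$.

While fewer than $k^{T-2}$ distinct leaves of tree $(i,j)$ have been requested, generate each new label from its conditional law given the earlier labels in that tree. By Lemma 5, this requires no knowledge of $b_{ij}$ and leaves the conditional law of $b_{ij}$ unchanged. When leaf number $k^{T-2}$ is requested, toss coin $i$ to obtain $b_{ij}$, and condition on it from then on. The simulation is exact and uses at most $B=N/k^{T-2}$ tosses.

We finish with Assouad's argument. Let $B_i$ count the tosses of coin $i$. The Kullback–Leibler divergence between the two possible coins is $2\theta\ln\frac{1+2\theta}{1-2\theta}\le16\theta^2$. By the chain rule and Pinsker's inequality, flipping $\sigma_i$ changes the law of the transcript by at most $(8\theta^2\,\mathbb E_\sigma B_i)^{1/2}$ in total variation. Averaging over $\sigma$ and $i$ with Jensen's inequality gives

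$$\mathbb E\,\mathrm{err}\ge\tfrac12\Big(1-\sqrt{8\theta^2B/m}\Big).$$

With (7), this yields $B\ge m/(800\theta^2)$. Hence

$$N\ge\Big(\frac m{10}\Big)^{T-2}\frac m{800\theta^2}\ge(\gamma_1n)^{T-1}\kappa^2.\qquad∎$$

### 4.2 Upper bound

We use recursive multilevel Monte Carlo [27, 12], measured in the supremum norm.

Put $\eta=\varepsilon/(4T)$. Replace each $X_t$ by an $\eta$-net in $X_t$ with at most $M=(3/\eta)^n$ points. Rounding a policy to the nets increases its cost by at most $\varepsilon/2$, and restricting to the nets cannot decrease $V$. It therefore suffices to estimate the restricted $W_1$ within $\varepsilon/4$ in supremum norm, and to minimize $f_1$ plus the estimate. From now on, $W_t$ and $Q_t$ refer to the restricted problem. They are vectors with at most $M$ entries, all in $[0,T]$.

Write $\|Y\|_*=(\mathbb E\|Y\|_\infty^2)^{1/2}$. Nemirovski's inequality [28] states that independent centered random vectors in $\mathbb R^M$, with $M\ge3$, satisfy

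$$\Big\|\sum_iY_i\Big\|_*^2\le2e\ln M\sum_i\|Y_i\|_*^2.$$

Set $R=\lceil\log_2(8T\kappa)\rceil$, $H=\lceil72e(R+T)\ln M\rceil$ and $A=12(R+T)H$.

*Claim. For every history $\xi_{[t]}$ and integer $0\le r\le R+t-1$, one can estimate $W_t$ with $\|\cdot\|_*$-error at most $T2^{-r}$, using at most $A^{T-t}4^r$ calls.*

The claim is trivial for $t=T$. Let $t<T$, and sample a child $\xi_{t+1}$. For $j\ge1$, estimate $W_{t+1}$ at this child with precision parameter $j$. Insert the estimate into the minimization defining $Q_{t+1}$, and call the result $Z^j$. Put $Z^0=0$.

Minimization is nonexpansive in the supremum norm, so $\|Z^j-Q_{t+1}\|_*\le T2^{-j}$. Let $\Delta_j=Z^j-Z^{j-1}$, with both terms computed at the same child. Then $\|\Delta_j-\mathbb E\Delta_j\|_*\le6T2^{-j}$.

For $j=1,\dots,r+1$, average $N_j=H4^{r+1-j}$ independent copies of $\Delta_j$, each with a fresh child, and add these averages. The sum has mean $\mathbb EZ^{r+1}$, which is within $T2^{-r-1}$ of $W_t$. Its squared $\|\cdot\|_*$-deviation from its mean is at most

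$$2e\ln M\sum_{j=1}^{r+1}\frac{36T^24^{-j}}{N_j}\le T^24^{-r-1}.$$

The number of calls is at most

$$\sum_{j=1}^{r+1}N_j\big(1+2A^{T-t-1}4^j\big)\le12(r+1)H\,A^{T-t-1}4^r\le A^{T-t}4^r.$$

This proves the claim.

Take $t=1$ and $r=R$. The root-mean-square error is at most $\varepsilon/8$, so the error is at most $\varepsilon/4$ with probability at least $3/4$. Since $\kappa\ge10^T$, we have $A=O(n\log^3\kappa)$. Also $4^R\le256T^2\kappa^2$ and $T^2\le4^{T-1}$, which gives the stated bound. ∎

## 5. Proof of Theorem 4

### 5.1 A game with few states

A *coin game* has a finite state set $S$ and two distinct starting states $s^0,s^1$. For each $t=2,\dots,T$, it specifies an index $j(t)\in\{2,\dots,t\}$ and an edge set $E_t\subseteq S\times\{0,1\}\times S$.

At time $t$, the coin $\xi_t$ is tossed. A player in state $s$, who has seen $\xi_{[t]}$, must choose an edge $(s,\xi_{j(t)},s')\in E_t$ and move to $s'$. She loses if there is no such edge, and wins if she completes all moves. Let $\omega(s)$ be her best winning probability from $s$. The essential feature is that old coins can be read again.

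**Lemma 8.** *Given a quantified Boolean formula with truth value $\beta\in\{0,1\}$, one can construct in polynomial time a coin game with $\omega(s^\beta)=1$ and $\omega(s^{1-\beta})\le1/4$.*

*Proof.* We recall Shen's protocol [22] and then implement it with polynomially many states.

*Arithmetization.* We may assume that the formula is $\mathsf Q_1z_1\cdots\mathsf Q_dz_d\,\varphi$, where $\varphi$ is a CNF with at most three literals per clause. We may also assume that each variable occurs at most three times. To arrange this, replace the occurrences of each variable $z$ by new innermost existential variables $z^1,\dots,z^p$, and add the implications $z\to z^1\to\dots\to z^p\to z$.

Let $K=d(d+1)$, and let $\mathbb F$ be a field of size $q=2^b$ with $12K\le q<24K$. Reading $\neg z$ as $1-z$, put

$$P_K=\prod_{\text{clauses}}\Big(1-\prod_{\text{literals }l\text{ in the clause}}(1-l)\Big).$$

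For a polynomial $P$ and a variable $z_j$, let $P^0,P^1$ be the results of setting $z_j$ to $0$ and $1$. Define

$$\forall_jP=P^0P^1,\qquad\exists_jP=1-(1-P^0)(1-P^1),\qquad\mathsf L_jP=(1-z_j)P^0+z_jP^1.$$

Let $O_1,\dots,O_K$ be the sequence

$$\mathsf Q_1,\mathsf L_1,\dots,\mathsf L_d,\ \ \mathsf Q_2,\mathsf L_1,\dots,\mathsf L_d,\ \ \dots,\ \ \mathsf Q_d,\mathsf L_1,\dots,\mathsf L_d,$$

and put $P_{k-1}=O_kP_k$. Each quantifier is applied to a multilinear polynomial, so every $P_k$ has degree at most three in each variable. The operators $\mathsf L_j$ preserve values at Boolean points, so $P_0(0,\dots,0)=\beta$.

Let $O_k$ act on variable $j_k$. For $r\in\mathbb F^d$, let $p_{k,r}(u)$ be $P_k$ evaluated at $r$ with coordinate $j_k$ replaced by $u$. The three formulas above give an explicit function $\Gamma_k$ with

$$P_{k-1}(r)=\Gamma_k\big(p_{k,r}(0),p_{k,r}(1),r_{j_k}\big).$$

*Protocol.* Start with $r=0$ and a claim $a\in\{0,1\}$, corresponding to the state $s^a$. In round $k=1,\dots,K$:

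1. The player chooses a univariate polynomial $p$ of degree at most three with $\Gamma_k(p(0),p(1),r_{j_k})=a$.
2. A uniform $u_k\in\mathbb F$ is drawn, and we set $r_{j_k}\leftarrow u_k$ and $a\leftarrow p(u_k)$.

The player wins if $a=P_K(r)$ at the end.

If the initial claim is $\beta$, she always wins by choosing $p=p_{k,r}$. If $a\ne P_{k-1}(r)$ before round $k$, then every admissible $p$ differs from $p_{k,r}$. The updated claim is then correct with probability at most $3/q$. So a false initial claim wins with probability at most $3K/q\le1/4$.

*Implementation.* The state does not store $r$. At any point of the protocol, each coordinate of $r$ is either zero or equal to some $u_{k'}$, where $k'$ is known in advance. It can therefore be loaded into the state in $b$ forced moves, by rereading the coins that defined $u_{k'}$.

Round $k$ first loads $r_{j_k}$. One move then selects $p$, with edges only for admissible polynomials. The next $b$ moves have $j(t)=t$ and load fresh coins, which define $u_k$. A last move updates $a$. Moves that need no coin have the same edges for both bit values.

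For the final test, process the clauses in order. Load the at most three coordinates of each clause and multiply its value into an accumulator. The last move is available only if the accumulator equals $a$.

A state holds a constant number of field elements, so $|S|=q^{O(1)}$. The number of moves is polynomial. Each $u_k$ is independent of all coins seen when $p$ was chosen, so the analysis of the protocol applies. ∎

### 5.2 From the game to a linear program

**Variables.** The first-stage decision is $\lambda\in[0,1]$. Let $\mathrm{in}_1\in\mathbb R^S$ put mass $\lambda$ on $s^1$ and mass $1-\lambda$ on $s^0$. Stage $t\ge2$ has:

- a flow $y_t\in[0,1]^{E_t}$;
- a memory variable $\mu_{t,\tau}\in[0,1]$ for each $\tau$ with $j(\tau)\le t\le\tau$, intended to carry the coin read at time $\tau$.

Let $\mathrm{out}_t(s)$ and $\mathrm{in}_t(s)$ be the total flows on edges of $E_t$ leaving and entering $s$. Let $Y_t^0$ and $Y_t^1$ be the total flows on edges with bit $0$ and bit $1$.

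**Cost.** The total cost is $|1-Y_T^0-Y_T^1|+\sum_{t=2}^T(F_t+R_t+M_t)$, where

$$F_t=\|\mathrm{out}_t-\mathrm{in}_{t-1}\|_1,\qquad R_t=|Y_t^1-\mu_{t,t}|+|Y_t^0-1+\mu_{t,t}|,$$

$$M_\tau=|\mu_{j(\tau),\tau}-\xi_{j(\tau)}|+\sum_{t=j(\tau)+1}^{\tau}|\mu_{t,\tau}-\mu_{t-1,\tau}|.$$

Each absolute value involves only $x_{t-1}$, $x_t$ and $\xi_t$ for a single $t$, with coefficients in $\{0,\pm1\}$. So this is an instance of (2), of polynomial size.

**Lemma 9.** *For the game of Lemma 8, $V(\beta)=0$ and $V(\lambda)\ge\frac34|\lambda-\beta|$.*

*Proof.* For $\lambda=\beta$, copy the coins faithfully and send a unit flow along a strategy that always wins. Every cost term vanishes.

For the lower bound, let $\omega_t(s)$ be the best winning probability from state $s$ after time $t$, given $\xi_{[t]}$. Put

$$\bar\omega_t(s)=\max\{\omega_t(s'):(s,\xi_{j(t)},s')\in E_t\},\qquad\max\emptyset=0.$$

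Then $\omega_T\equiv1$, $\omega_{t-1}=\mathbb E[\bar\omega_t\mid\xi_{[t-1]}]$ and $\omega_1=\omega$. All these values lie in $[0,1]$.

Fix any policy. The triangle inequality gives $|\mu_{t,t}-\xi_{j(t)}|\le M_t$. Hence the total flow at time $t$ on edges whose bit differs from $\xi_{j(t)}$ is at most $R_t+M_t$. Every other edge from $s$ to $s'$ satisfies $\omega_t(s')\le\bar\omega_t(s)$. Therefore

$$\langle\mathrm{in}_t,\omega_t\rangle\le\langle\mathrm{out}_t,\bar\omega_t\rangle+R_t+M_t\le\langle\mathrm{in}_{t-1},\bar\omega_t\rangle+F_t+R_t+M_t.$$

The vector $\mathrm{in}_{t-1}$ depends only on $\xi_{[t-1]}$, so $\mathbb E\langle\mathrm{in}_{t-1},\bar\omega_t\rangle=\mathbb E\langle\mathrm{in}_{t-1},\omega_{t-1}\rangle$. Taking expectations and summing over $t$ gives

$$\mathbb E[Y_T^0+Y_T^1]\le\langle\mathrm{in}_1,\omega\rangle+\mathbb E\sum_{t=2}^T(F_t+R_t+M_t).$$

The expected total cost is thus at least $1-\lambda\,\omega(s^1)-(1-\lambda)\,\omega(s^0)\ge\frac34|\lambda-\beta|$. ∎

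*Proof of Theorem 4.* Computing $\beta$ is PSPACE-hard. By Lemma 9, a $1/4$-optimal $\lambda$ satisfies $|\lambda-\beta|\le1/3$, and so determines $\beta$. This proves (b).

For (a), add the first-stage cost $|1-\lambda|$. If $\beta=1$, the optimal value is zero. If $\beta=0$, it is at least $\min_\lambda(1-\lambda+\frac34\lambda)=\frac34$.

For (c), restrict all decisions to a dyadic grid of mesh $2^{-p}/\mathrm{poly}(\text{size})$. Rounding a policy to the grid changes its cost by at most $2^{-p}$. Evaluate the dynamic programming recursion depth first, enumerating grid points and coin values. The depth is $T$, and each level stores polynomially many bits. ∎

### 5.3 Consequences

**Corollary 10.**

*(a) Let the noise in (2) range over $[0,1]^{T-1}$. Replace the expectation by its supremum over any family of distributions that contains the fair-coin law. It remains PSPACE-hard to distinguish value $0$ from value at least $3/4$.*

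*(b) Unless PSPACE = BPP, no polynomial-time data-driven method finds $1/4$-optimal first-stage decisions for (2) from polynomially many sample paths.*

*(c) Unless PSPACE = MA, instances of (2) do not always have $1/4$-optimal policies computable by polynomial-size circuits.*

*Proof.* (a) Use the instances of Theorem 4(a). When $\beta=0$, the bound $3/4$ persists because the family contains the fair-coin law. When $\beta=1$, extend the zero-cost policy to $\zeta\in[0,1]^{T-1}$ by $\tilde x_t(\zeta)=\mathbb E\,x_t(\xi')$, where the $\xi'_s\sim\mathrm{Bernoulli}(\zeta_s)$ are independent. This policy is nonanticipative and stays in the box. The residuals are affine in the decisions and the noise, so they vanish for every $\zeta$.

(b) The sample paths can be generated by tossing coins. Apply Theorem 4(b).

(c) The circuits would certify that $v^*=0$ rather than $v^*\ge3/4$. Costs are polynomially bounded, so a randomized verifier can estimate the policy's expected cost within $1/8$ by simulation. ∎

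Part (a) covers Wasserstein balls of any order and radius around the true law. It also covers multistage adjustable robust linear optimization over a box, which is the sample robust model of [2] with one data point and the $\ell_\infty$ norm. Part (c) covers every class of decision rules with polynomial description length and evaluation time.

## 6. Scope and open problems

The lower bounds in Theorems 1 and 3 use dependent noise. The algorithm in Theorem 3 is efficient in samples only, since its nets have size exponential in $n$. Theorem 4 needs growing dimension: with independent noise and fixed dimension, bounds polynomial in $T$ and $1/\varepsilon$ are known [29].

Two questions remain. Theorem 1 places the optimal branching factor between $\kappa^2/T$ and $T^2\kappa^2$, up to constants, and does not determine the power of $T$. Our constructions also do not decide whether problems with a scalar decision and dependent noise, such as optimal stopping, have sample complexity $\mathrm{poly}(T,1/\varepsilon)$.
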